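\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{plain}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F_p}
\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Tor}{Tor}

\title[Graphs of retracts and Artin groups of type FC]{Virtual residual $p$-finiteness of graphs of retracts and of Artin groups of type FC}
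\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite graph of finitely generated, virtually residually $p$-finite groups has virtually residually $p$-finite fundamental group whenever its edge groups are retracts. The finite index subgroup must in general depend on $p$. We also prove that every Artin group of type FC has one finite index subgroup that is residually $p$-finite for all primes $p$. In particular, these Artin groups are residually finite.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{graph of retracts} is a finite connected graph of finitely generated groups in which every edge group is a retract of the adjacent vertex groups. If the vertex groups are free and the edge groups are free factors, we obtain the algebraically clean graphs of free groups studied by Jankiewicz and Schreve \cite{JS}. Other examples are graphs of abelian groups along direct summands, and the standard splittings of even Artin groups.

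\subsection{Virtual residual $p$-finiteness}
Let $p$ be a prime. A group is \emph{residually $p$-finite} if its normal subgroups of $p$-power index intersect trivially. The main theorem of \cite{JS} says that fundamental groups of algebraically clean graphs of free groups have this property virtually. We remove the assumption of freeness and replace free factors by retracts.

\begin{Theorem}\label{thm:retracts}
If the vertex groups of a graph of retracts are virtually residually $p$-finite, then so is its fundamental group.
\end{Theorem}

Aschenbrenner and Friedl \cite{AF} treated the case where all edge maps are isomorphisms, and the argument of \cite{JS} reaches free factors by extending the edge maps to automorphisms. Such extensions need not exist for retracts. We use instead the fact that a finite category has only finitely many simple representations. Amalgams of two residually $p$-finite groups over a common retract were already known to be residually $p$-finite \cite{BS}.

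Virtual retracts cannot be allowed in Theorem~\ref{thm:retracts}, as the simple groups of Burger and Mozes show \cite{BM}. Nor can the subgroup be made independent of $p$, even in the setting of \cite{JS}.

\begin{Theorem}\label{thm:sharp}
There is a semidirect product of two finite rank free groups in which each finite index subgroup is residually $p$-finite for only finitely many primes $p$.
\end{Theorem}

\subsection{Artin groups}
Let $(W,S)$ be a Coxeter system with $S$ finite and with labels $m_{st}$, and let $A$ be its Artin group. A subset $Y\subseteq S$ generates subgroups $W_Y\le W$ and $A_Y\le A$, and is \emph{spherical} if $W_Y$ is finite. The group $A$ is of \emph{type FC} if $Y$ is spherical whenever $m_{st}<\infty$ for all $s,t\in Y$. This includes every Artin group with a triangle-free defining graph.

\begin{Theorem}\label{thm:FC}
Every Artin group $A$ of type FC has a finite index normal subgroup $G$ such that, for every prime $p$,
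\begin{enumerate}
\item $G$ is residually $p$-finite, and
\item for each $Y\subseteq S$, the subgroup $G\cap A_Y$ is closed in the pro-$p$ topology of $G$, and the induced topology is its own pro-$p$ topology.
\end{enumerate}
In particular, $A$ is residually finite and its parabolic subgroups are separable.
\end{Theorem}

By \cite{Rh}, it also follows that $A$ is virtually bi-orderable. Residual finiteness in type FC was posed as a problem in \cite{BJP}. It was known in spherical type, for even labels \cite{BMP}, for forests and certain graphs built from them \cite{BJP}, for the graphs in \cite{Ja}, and for triangle-free graphs with no $4$-cycle labelled only by $2$ \cite{Go}. For residual $p$-finiteness of even Artin groups see \cite{ELM}. The possibility of a single subgroup that works for all primes was raised in \cite{JS} for the Artin groups considered there, and Theorem~\ref{thm:FC} confirms it for those of type FC.

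Theorem~\ref{thm:FC} is not a special case of Theorem~\ref{thm:retracts}. Retractions are available only on the pure Artin group, which has infinite index when $W$ is infinite. We replace them by retractions of graded algebras, and compute the graded algebra of the completed group ring one amalgam at a time. This is in the spirit of Higman's theorem \cite{Hi} and of Lichtman's theorem on amalgams (see \cite{LMW}). The argument needs the FC hypothesis, and we do not settle the question for all Artin groups. Outside type FC we obtain the following strengthening of the residual finiteness in \cite[Thm 1.5]{JS}.

\begin{Corollary}\label{cor:even}
An even Artin group whose defining graph has no $4$-clique is virtually residually $p$-finite for every prime $p$.
\end{Corollary}

\subsection{Cohomology of pro-$p$ completions}
A group is \emph{cohomologically $p$-complete} if the map to its pro-$p$ completion induces an isomorphism on cohomology with coefficients in $\F$. The first part of the next theorem contains \cite[Thm 1.2(2)]{JS}.

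\begin{Theorem}\label{thm:complete}
\begin{enumerate}
\item If the vertex groups of a graph of retracts are residually $p$-finite and cohomologically $p$-complete, then its fundamental group is virtually cohomologically $p$-complete.
\item The group $G$ of Theorem~\ref{thm:FC} is cohomologically $p$-complete for all $p$, provided that each irreducible spherical subset of $S$ has type $A_n$, $B_n$ or $I_2(m)$. This holds for all triangle-free defining graphs.
\end{enumerate}
\end{Theorem}

\section{Graphs of retracts}
From now on $p$ is a fixed prime. We write $f_e\colon G_e\to G_{\tau(e)}$ for the edge maps of a graph of groups, where $G_e=G_{\bar e}$. In a graph of retracts we fix left inverses $r_e$ of the maps $f_e$.

\subsection{Functorial subgroups}
For a group $H$, let $I$ be the augmentation ideal of $\F H$. Put $\gr\F H=\bigoplus I^n/I^{n+1}$ and $D_n(H)=\{h: h-1\in I^n\}$. We use the following standard facts. The $D_n(H)$ form a central series, and $h\mapsto h-1$ embeds $D_n(H)/D_{n+1}(H)$ in $I^n/I^{n+1}$, which is naturally a quotient of $H_1(H;\F)^{\otimes n}$. If $H$ is residually $p$-finite, then $\bigcap D_n(H)=1$. If $H$ is finitely generated, then the $D_n(H)$ have $p$-power index and form a basis of its pro-$p$ topology.

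Let $\fV_m(H)$ be the intersection of the subgroups of index at most $m$. It has finite index when $H$ is finitely generated. Both $D_n$ and $\fV_m$ are respected by all homomorphisms. So if $\fV$ is one of these operations, or a composite of them, and $r\colon H\to C$ is a retraction, then
\begin{equation}\label{eq:functorial}
\fV(C)=C\cap\fV(H)=r(\fV(H)).
\end{equation}

\subsection{A criterion for graphs of finite $p$-groups}
Filtrations $(G_{x,i})_i$ of the vertex and edge groups $G_x$ are \emph{compatible} if $G_{e,i}=f_e^{-1}(G_{\tau(e),i})$ for all $e$ and $i$. The next lemma is a form of the criteria in \cite{Hi,AF,Wi}.

\begin{Lemma}\label{lem:criterion}
Let $\cG$ be a finite graph of finite $p$-groups with compatible central series $(G_{x,i})_i$. Suppose that for each $i$ there are injections of the groups $G_{x,i}/G_{x,i+1}$ into one finite $\F$-vector space $V_i$ which commute with the edge maps. Then $\pi_1\cG$ has a free normal subgroup of $p$-power index, and hence is residually $p$-finite.
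\end{Lemma}
\begin{proof}
We induct on the length of the series. Let $Z_x$ be the last terms, with injections $\iota_x\colon Z_x\to V$. The fundamental group of the graph of groups $G_x/Z_x$ has a free normal subgroup of $p$-power index. Let $U\le\pi_1\cG$ be its preimage. The stabilizers for the action of $U$ on the Bass--Serre tree are the groups $gZ_xg^{-1}$. Since $Z_x$ is central in $G_x$, the maps $gzg^{-1}\mapsto\iota_x(z)$ are well defined. They commute with conjugation and with the inclusions of edge stabilizers, so they extend to a homomorphism $U\to V$. Its kernel acts freely on the tree and contains $U^p[U,U]$, which is the required subgroup.
\end{proof}

\subsection{Main proof}
A graph of groups is \emph{$p$-efficient} if its fundamental group is residually $p$-finite, and the vertex and edge groups are closed in the pro-$p$ topology and inherit their own pro-$p$ topologies.

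\begin{proof}[Proof of Theorem~\ref{thm:retracts}]
Let $\cG$ be the graph of retracts and $\Gamma$ its underlying graph.

\setcounter{step}{0}
\begin{step} We may assume that the vertex groups are residually $p$-finite.\end{step}
Choose $m$ so that each $\fV_m(G_v)$ is residually $p$-finite. By \eqref{eq:functorial}, the groups $G_x/\fV_m(G_x)$ form a graph of finite groups, whose fundamental group has a free normal subgroup of finite index. The preimage of this subgroup in $\pi_1\cG$ splits as a finite graph of groups whose edge maps are copies of the inclusions $\fV_m(G_e)\to\fV_m(G_{\tau(e)})$. By \eqref{eq:functorial}, this is again a graph of retracts.

\begin{step} The Zassenhaus filtrations $D_n(G_x)$ have a refinement with finitely many types of layers.\end{step}
Let $\mathcal K$ be the following category. Its objects are the vertices and unoriented edges of $\Gamma$. Its morphisms $x\to y$ are the linear maps $H_1(G_x;\F)\to H_1(G_y;\F)$ induced by composites of the maps $f_e$ and $r_e$. This category is finite. Its representations over $\F$ are the modules over a finite dimensional algebra, so only finitely many of them are simple.

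The map that a homomorphism induces on $D_n/D_{n+1}$ is determined by the map it induces on $H_1(-;\F)$. Therefore $x\mapsto D_n(G_x)/D_{n+1}(G_x)$ is a representation of $\mathcal K$. Choose a composition series of it for each $n$. We obtain central filtrations $(G_{x,i})_i$ that refine $(D_n(G_x))_n$ and are preserved by all $f_e$ and $r_e$. They are compatible because $r_ef_e$ is the identity. Each layer $x\mapsto G_{x,i}/G_{x,i+1}$ is a simple representation of $\mathcal K$.

\begin{step} There is a finite cover $\Gamma'\to\Gamma$ over which every layer embeds in a single vector space.\end{step}
Let $L$ be a simple representation. The maps $L(f_e)$ are injective. Choose a finite vector space $V$ and injections $\iota_v\colon L(v)\to V$. For each edge choose $g_e=g_{\bar e}^{-1}\in\GL(V)$ with
\[
g_e\,\iota_{\tau(e)}L(f_e)=\iota_{\tau(\bar e)}L(f_{\bar e}).
\]
Consider the cover of $\Gamma$ with vertices $(v,h)$, for $h\in\GL(V)$, in which the lifts of $e$ join $(\tau(\bar e),h)$ to $(\tau(e),hg_e)$. On this cover the injections $h\iota_v$ agree along the edges. Let $\Gamma'$ be a connected finite graph covering these covers, for all the finitely many $L$.

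\begin{step} The pullback $\cG'$ of $\cG$ to $\Gamma'$ is $p$-efficient.\end{step}
Let $\cG'_i$ be the graph of groups $G_x/G_{x,i}$ over $\Gamma'$. By Step 3 and Lemma~\ref{lem:criterion}, $\pi_1\cG'_i$ is residually $p$-finite. So each $G_x/G_{x,i}$ injects into a finite $p$-quotient of $\pi_1\cG'$, and $G_x$ inherits its own pro-$p$ topology.

An element $g\in G_{\tau(e)}$ lies outside $f_e(G_e)$ exactly when $f_er_e(g)\neq g$. This inequality persists modulo $G_{\tau(e),i}$ for large $i$. Hence every reduced word of $\cG'$ remains reduced in $\cG'_i$ for large $i$. It follows that a nontrivial element of $\pi_1\cG'$ survives in some $\pi_1\cG'_i$, and that an element outside $G_x$ stays outside the finite image of $G_x$. Thus $\cG'$ is $p$-efficient. Since $\pi_1\cG'$ has finite index in $\pi_1\cG$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
We induct on $|S|$. If the defining graph is complete, then $A$ is spherical of rank at most two or is an even triangle Artin group, and the claim is in \cite[\S1.4]{JS}. Otherwise $m_{uu'}=\infty$ for some $u,u'$, and $A$ is the amalgam of $A_{S-u}$ and $A_{S-u'}$ over $A_{S-\{u,u'\}}$. As the labels are even, killing a generator defines a retraction. So Theorem~\ref{thm:retracts} applies.
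\end{proof}

\subsection{Dependence on the prime}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $F$ be free of rank $5$, and let $Q$ be a finite rank free group mapping onto $\Aut(F)$. Every finite index subgroup of $F\rtimes Q$ contains some $K\rtimes Q'$, where $K$ is characteristic of finite index in $F$ and $Q'$ has finite index in $Q$. The image $\Gamma$ of $Q'$ has finite index in $\Aut(F)$, which has property (T) by \cite{KNO}. So $\Gamma^{ab}$ is finite.

Suppose that $p$ does not divide $|\Gamma^{ab}|$, and let $\varphi$ map $K\rtimes Q'$ to a finite $p$-group. The conjugation action of $Q'$ on $\varphi(K)$ factors through a $p$-quotient of $\Gamma$, so it is trivial. But $\Gamma$ contains the conjugations by a finite index subgroup $K_1\le K$. Hence every such $\varphi$ kills the nontrivial group $[K_1,K]$.
\end{proof}

\section{Coxeter groups of type FC}
Assume from now on that $A$ is of type FC. In this section we construct a finite index subgroup $N\le W$, independent of $p$, and control its pro-$p$ topology.

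\subsection{Labelling the Davis complex}
The vertices of the cubical Davis complex $\Sigma$ are the cosets $wW_T$ with $T$ spherical, and its cubes are the intervals for inclusion. In type FC it is CAT(0) \cite{CD}. The base vertex is $W_\emptyset$. The cosets contained in $W_Y$ span a convex subcomplex $\Sigma_Y$.

Let $\Phi_Y$ be the set of reflections of $W_Y$, and let $\Phi_\sigma$ be the set of reflections fixing a vertex $\sigma$. We write $wa$ for the conjugate of a reflection $a$ by $w$, and $\pm\alpha_a$ for its roots. A \emph{flat} is a set of the form $\Phi_\sigma$. Recall that $F\subseteq\Phi_\sigma$ is a flat exactly when it contains every $a\in\Phi_\sigma$ whose root is in the span of the roots of $F$. In that case $F=\Phi_\tau$ for some coset $\tau\subseteq\sigma$. The fixed set $\Fix(F)$ of a flat is a convex subcomplex, and it meets $\Sigma_Y$ if and only if $F\subseteq\Phi_Y$.

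Let $\mathcal O$ be the ring generated by the numbers $2\cos(\pi/m_{st})$. Let $V$ be the free $\mathcal O$-module on the symbols $\alpha_s,\omega_s$ $(s\in S)$, with the symmetric form
\[
(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st}),\qquad(\alpha_s,\omega_t)=\delta_{st},\qquad(\omega_s,\omega_t)=0.
\]
The group $W$ acts on $V$ by $s(v)=v-(v,\alpha_s)\alpha_s$. It preserves the form, and $W_{S-u}$ fixes $\omega_u$. For $g\in W_T$ and $u,u'\in T$ we claim that
\begin{equation}\label{eq:doublecoset}
(\omega_u,g\omega_{u'})=0\iff g\in W_{T-u}W_{T-u'}.
\end{equation}
The pairing depends only on the double coset and vanishes at $g=1$. Let $g=s_1\cdots s_r\ne1$ be a shortest word in its double coset, so that $s_1=u$. Then
\[
\omega_{u'}-g\omega_{u'}=\sum_i(\omega_{u'},\,s_r\cdots s_{i+1}\alpha_{s_i})\,\alpha_{s_i},
\]
and the coefficients are nonnegative because the roots $s_r\cdots s_{i+1}\alpha_{s_i}$ are positive. If the first coefficient vanished, the reflection $g^{-1}ug$ would lie in $W_{T-u'}$, and $ug$ would be a shorter element of the double coset. So $(\omega_u,g\omega_{u'})<0$, which proves \eqref{eq:doublecoset}.

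Choose a maximal ideal $\fl\subset\mathcal O$ such that, for every spherical $T$, the nonzero pairings in \eqref{eq:doublecoset} stay nonzero modulo $\fl$, and independent sets of roots of $W_T$ stay independent. This only requires $\fl$ to avoid finitely many nonzero elements. A bar denotes reduction modulo $\fl$. Let $W(\fl)$ be the kernel of the action on the finite set $V/\fl V$. By \eqref{eq:doublecoset} it meets each spherical $W_T$ trivially, so it acts freely on $\Sigma$.

Orient the edge from $wW_{T-u}$ to $wW_T$ and give it the \emph{label} $(u,w\bar\omega_u)$. Parallel edges have the same label and orientation. Let $\Delta$ be the finite set of labels, and let $\Delta_Y$ consist of those with $u\in Y$. Say that $(u,\lambda)$ and $(u',\lambda')$ \emph{commute} if $u\ne u'$, $m_{uu'}<\infty$ and $(\lambda,\lambda')=0$. For a reflection $a$ and a set $F$ of reflections put
\[
a^\perp=\{(u,\lambda)\in\Delta:(\lambda,\bar\alpha_a)=0\},\qquad F^\perp=\bigcap_{a\in F}a^\perp.
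\]

\begin{Lemma}\label{lem:labels}
Let $\sigma$ be a vertex of $\Sigma$.
\begin{enumerate}
\item Distinct edges at $\sigma$ have distinct labels. Two of them span a square if and only if their labels commute.
\item An edge at $\sigma$ is fixed by $a\in\Phi_\sigma$ if and only if its label is in $a^\perp$.
\item An element $a\in\Phi_\sigma$ is determined by $\pm\bar\alpha_a$. For every $Z\subseteq\Delta$, the set $\{a\in\Phi_\sigma:Z\subseteq a^\perp\}$ is a flat.
\end{enumerate}
\end{Lemma}
\begin{proof}
We may take $\sigma=W_T$. The outgoing edges have labels $(u,\bar\omega_u)$, where $u\notin T$ and $T\cup\{u\}$ is spherical. The incoming edges come from the cosets $gW_{T-u}$ with $g\in W_T$, and have labels $(u,g\bar\omega_u)$.

By the FC condition, two outgoing edges span a square exactly when $m_{uu'}<\infty$. An outgoing and an incoming edge always span a square, and their labels commute. For two incoming edges, \eqref{eq:doublecoset} shows that $(g\bar\omega_u,g'\bar\omega_{u'})=0$ exactly when $gW_{T-u}$ meets $g'W_{T-u'}$. Taking $u=u'$ shows that the labels are distinct, and taking $u\neq u'$ gives the statement on squares. This proves (1).

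A reflection $a\in\Phi_T$ fixes every outgoing edge, and $(\omega_u,\alpha_a)=0$ for $u\notin T$. It fixes $gW_{T-u}$ exactly when $g^{-1}\alpha_a$ is in the span of the $\alpha_s$ with $s\in T-u$, that is, when $(g\omega_u,\alpha_a)=0$. Reduction modulo $\fl$ preserves both dependence and independence among the roots of $W_T$. This gives (2) and (3).
\end{proof}

\subsection{A tower of subgroups}
Let $\A$ be the right-angled Artin group generated by $\Delta$, with the above commuting pairs as relations. For $Z\subseteq\Delta$, let $\rho_Z\colon\A\to\A_Z$ be the retraction that kills the other generators. Reading labels along paths from the base vertex defines a map $x\colon\Sigma^{(0)}\to\A$.

By Lemma~\ref{lem:labels}(1), the labelling is a local isometry to the Salvetti complex of $\A$. So $x$ embeds $\Sigma$ as a convex subcomplex of its universal cover \cite{HW}. In this universal cover or any of its quotients, a \emph{$Z$-face} is a component of the union of the cubes with labels in $Z$. Thus $\Sigma_Y$ is the intersection of $\Sigma$ with a $\Delta_Y$-face, and by Lemma~\ref{lem:labels}(2), $\Fix(F)$ is the intersection of $\Sigma$ with an $F^\perp$-face.

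The group $W$ permutes $\Delta$ and hence acts on $\A$. Writing $x(w)=x(wW_\emptyset)$, we have $x(w\sigma)=x(w)\,w(x(\sigma))$. In particular $x$ is an injective homomorphism on $W(\fl)$. Let $m$ be the number of vertices of $W(\fl)\backslash\Sigma$, and for $k\geq1$ put
\[
\A(k)=D_k(\fV_m(\A)),\qquad Q(k)=\A/\A(k),\qquad N(k)=\{n\in W(\fl):x(n)\in\A(k)\}.
\]
The subgroups $N(k)$ are normal in $W$ and have $p$-power index in $N=N(1)$, which does not depend on $p$. They intersect trivially because $\A$ is residually $p$-finite. Write $N_Y=N\cap W_Y$ and $N_Y(k)=N(k)\cap W_Y$.

The retractions $\rho_Z$ commute, and they pass to $Q(k)$ and to $Q=\varprojlim Q(k)$. Therefore
\begin{equation}\label{eq:retractions}
Q_Z\cap Q_{Z'}=Q_{Z\cap Z'},\qquad g\in Q_ZQ_{Z'}\iff\rho_Z(g)^{-1}g\in Q_{Z'},
\end{equation}
and the same holds in $\A$ and in $Q(k)$. It follows that an element outside $\A_Z\A_{Z'}$ lies outside $Q(k)_ZQ(k)_{Z'}$ for large $k$.

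\begin{Proposition}\label{prop:tower}
\begin{enumerate}
\item For every $Y\subseteq S$, the subgroups $N_Y(k)$ form a basis of the pro-$p$ topology of $N_Y$.
\item For every $j$, the following holds for all large $k$, all vertices $\sigma,\sigma'$ and all $Z,Z'\subseteq\Delta$. If $x(\sigma)Q(k)_Z$ meets $x(\sigma')Q(k)_{Z'}$, then for some $n\in N(j)$ there is a path in $\Sigma$ from $n\sigma$ to $\sigma'$ that consists of edges labelled in $Z$ followed by edges labelled in $Z'$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $\cS(k)$ be the cover of the Salvetti complex with vertex set $Q(k)$, and let $\cS=\varprojlim\cS(k)$. This is a compact space with vertex set $Q$. Its $Z$-faces are the limits of $Z$-faces, and have vertex sets $gQ_Z$. We use \v Cech cohomology with coefficients in $\F$, which turns these inverse limits into direct limits. Call a compact space \emph{acyclic} if it is nonempty and connected and has $H^1=0$. By the Vietoris--Begle theorem \cite[Thm 6.9.15]{Sp}, a surjection with acyclic fibres induces isomorphisms on $H^0$ and $H^1$.

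Every face of $\cS$ is acyclic. Indeed, by \eqref{eq:functorial} a $Z$-face is the limit of the covers corresponding to the groups $D_k(\fV_m(\A_Z))$, and a homomorphism from one of these groups to $\F$ vanishes on a later one.

For $\delta\in\Delta$, let $\lk\delta$ be the set of labels commuting with $\delta$. Let $\cT_\delta$ be the profinite graph with vertex set $Q/Q_{\Delta-\delta}$ and edge set $Q/Q_{\lk\delta}$, where the edge of $g$ joins the vertices of $g$ and $g\delta$. Collapsing all other directions gives a map $\pi_\delta\colon\cS\to\cT_\delta$ whose fibres are copies of faces. So $\cT_\delta$ is acyclic.

Call a closed connected subgraph of $\cT_\delta$ a \emph{subtree}. Every closed subgraph has $H^1=0$, since its $1$-cochains extend to $\cT_\delta$. By Mayer--Vietoris, a nonempty intersection of two subtrees is a subtree. If three subtrees meet pairwise, then the union of two of them meets the third in a connected set, so all three have a common vertex. By induction the same holds for any finite number of subtrees. Call a subset of $\cS$ \emph{convex} if it has the form $\bigcap_\delta\pi_\delta^{-1}(\tau_\delta)$ for subtrees $\tau_\delta$. Faces are convex by \eqref{eq:retractions}.

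\setcounter{step}{0}
\begin{step} The intersection of a convex set with a $Z$-face is empty or acyclic.\end{step}
We induct on $|Z|$. For $\delta\notin Z$ the map $\pi_\delta$ is constant on the face. We impose the conditions for $\delta\in Z$ one at a time. Suppose that those imposed so far cut out an acyclic set $C$, and let $\delta$ be the next label. A nonempty fibre of $\pi_\delta|_C$ is a copy of the intersection of a convex set with a $(Z-\delta)$-face or a $(Z\cap\lk\delta)$-face. It is acyclic by induction. Hence $C\cap\pi_\delta^{-1}(\tau_\delta)$ maps with acyclic fibres onto $\pi_\delta(C)\cap\tau_\delta$, which is empty or a subtree. The claim follows from the Vietoris--Begle theorem.

\begin{step} Finitely many convex sets that meet pairwise have a common vertex.\end{step}
It suffices to consider sets $C_1,\dots,C_r$ that are each the preimage of a single subtree. They are connected by Step 1. Say $C_1=\pi_\delta^{-1}(\tau)$. The subtrees $\pi_\delta(C_i)$ meet pairwise, so they have a common vertex $v$. The face $\pi_\delta^{-1}(v)$ lies in $C_1$ and meets every $C_i$, so we may replace $C_1$ by it. Repeating this, we may assume that each $C_i$ is a face, with vertex set $g_iQ_{Z_i}$. After a translation $g_1=1$, and we may choose all $g_i$ in $Q_{Z_1}$. By induction on $r$, some vertex $g$ lies in $C_2,\dots,C_r$. Then $\rho_{Z_1}(g)$ lies in every $C_i$.

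\begin{step} The space $X=\varprojlim N(k)\backslash\Sigma$ is a convex subset of $\cS$.\end{step}
We use the canonical completion of Haglund and Wise \cite{HW}. Let $\delta$ act on the vertices of $W(\fl)\backslash\Sigma$ by exchanging the ends of every edge labelled $\delta$. By Lemma~\ref{lem:labels}(1) this defines a right action of $\A$, in which $\A(1)$ acts trivially. If $v_0$ is the base vertex, then $v_0x(\sigma)$ is the image of $\sigma$. Consequently, if $x(\sigma)$ and $x(\sigma')$ agree in $Q(k)$, then $\sigma'=n\sigma$ for some $n\in W(\fl)$, and in fact $n\in N(k)$. So $x$ embeds $N(k)\backslash\Sigma$ in $\cS(k)$.

Call the edge from $g$ to $g\delta$ \emph{allowed} if $v_0g$ is the initial vertex of an edge labelled $\delta$. By Lemma~\ref{lem:labels}(1), this depends only on the coset $g\A_{\lk\delta}\A(1)$, and $N(k)\backslash\Sigma$ is the base component of the union of the cubes of $\cS(k)$ with allowed edges. Hence $X$ is the base component of the corresponding union in $\cS$. Let $\tau_\delta$ be the base component of the subgraph of $\cT_\delta$ formed by all vertices and the images of the allowed edges. The set $\bigcap\pi_\delta^{-1}(\tau_\delta)$ contains $X$, has only allowed edges, and is connected by Step 1. So it equals $X$.

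\begin{step} We deduce (1) and (2).\end{step}
The intersection of $X$ with the $\Delta_Y$-face through $1$ is acyclic. Being connected, it equals $\varprojlim N_Y(k)\backslash\Sigma_Y$. Thus $\varinjlim H^1(N_Y(k);\F)=0$. Under a homomorphism from $N_Y$ to a finite $p$-group, the images of the $N_Y(k)$ stabilize, and the stable image has no quotient $\F$. It is therefore trivial, which proves (1).

Suppose that (2) fails for some $j$ and infinitely many $k$, with data $\sigma_k,\sigma_k',Z,Z'$. We may assume that $Z,Z'$ are fixed and that $x(\sigma_k),x(\sigma'_k)$ converge to vertices $y,y'\in X$. The $Z$-face through $y$, the $Z'$-face through $y'$, and $X$ meet pairwise. By Step 2 they have a common vertex, and by Step 1 each of the two faces meets $X$ in a connected set. So the images of $y$ and $y'$ in $N(j)\backslash\Sigma$ are joined by a path of the required form. For large $k$ these are the images of $\sigma_k$ and $\sigma_k'$, and lifting the path gives a contradiction.
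\end{proof}

\section{Artin groups of type FC}

\subsection{Pure Artin groups}
Let $P$ be the kernel of $A\to W$, and let $P_Y=P\cap A_Y$. Each $A_Y$ is the Artin group of $(W_Y,Y)$ \cite{vdL}. If $Y$ is not spherical, then $m_{uu'}=\infty$ for some $u,u'\in Y$, and
\begin{equation}\label{eq:amalgam}
A_Y=A_{Y_1}*_{A_{Y_0}}A_{Y_2},\qquad Y_1=Y-u,\quad Y_2=Y-u',\quad Y_0=Y_1\cap Y_2.
\end{equation}
The group $W_Y$ splits in the same way. We use three known facts.
\begin{itemize}
\item[(P1)] The abelianization of $P_Y$ has a basis $\{t_a\}_{a\in\Phi_Y}$, where $t_a$ is the class of $gs^2g^{-1}$ whenever $gsg^{-1}$ maps to $a$ \cite[Lem 1.12]{DH}.
\item[(P2)] For $Y'\subseteq Y$ there is a retraction $P_Y\to P_{Y'}$ that kills the classes $t_a$ with $a\notin\Phi_{Y'}$ \cite[Thm 2.2]{GP}, \cite[Prop 2.3]{BP}.
\item[(P3)] For spherical $T$, the group $P_T$ is residually torsion-free nilpotent \cite{Ma}. Being finitely generated, it is residually $p$-finite.
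\end{itemize}

\begin{Lemma}\label{lem:pure}
Each $P_Y$ is residually $p$-finite.
\end{Lemma}
\begin{proof}
We induct on $|Y|$, starting from (P3). The quotient of the Bass--Serre tree of \eqref{eq:amalgam} by $P_Y$ is the Bass--Serre tree of $W_Y$. So $P_Y$ is a tree product of conjugates of $P_{Y_1}$ and $P_{Y_2}$, and by (P2) the edge groups are retracts. Every element lies in the product over a finite subtree, and that product is a retract of $P_Y$. It is residually $p$-finite because this property is preserved by amalgams over a common retract \cite{BS}.
\end{proof}

\subsection{A graded model}
For spherical $T$, the algebra $\gr\F P_T$ is a connected graded Hopf algebra generated by the primitive elements $t_a$, $a\in\Phi_T$. Its relations form a $W_T$-invariant ideal of the free algebra on these generators. Translating by $W$, we get an ideal $\Rel_\sigma$ of $\F\langle t_a:a\in\Phi_\sigma\rangle$ for each vertex $\sigma$.

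If $\tau\subseteq\sigma$, then (P2) shows that $\Rel_\tau$ consists of the elements of $\Rel_\sigma$ involving only $\Phi_\tau$, and that killing the other generators maps $\Rel_\sigma$ into $\Rel_\tau$. For a flat $F$, the set $\Fix(F)$ is connected. Hence $\Rel(F)=\Rel_\sigma\cap\F\langle t_a:a\in F\rangle$ is the same for all vertices $\sigma\in\Fix(F)$. Define
\[
B_Y=\F\langle t_a:a\in\Phi_Y\rangle\big/\big(\Rel(F):F\subseteq\Phi_Y\text{ a flat}\big),\qquad B=B_S.
\]
There is a $W_Y$-equivariant surjection $B_Y\to\gr\F P_Y$, which is an isomorphism when $Y$ is spherical.

The \emph{$k$-colour} of a reflection $a$ is the pair
\[
c_k(a)=\big(\pm\bar\alpha_a,\ x(\sigma)Q(k)_{a^\perp}\big),
\]
where $\sigma$ is any vertex fixed by $a$. It determines $c_j(a)$ for $j\le k$. The group $W/N(k)$ acts on the finite set of $k$-colours. Let $B(k)$ be the Hopf algebra obtained from $B$ by identifying generators of the same $k$-colour.

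Call a set $\cC$ of $k$-colours \emph{closed} if $\{a\in\Phi_\sigma:c_k(a)\in\cC\}$ is a flat for every vertex $\sigma$. For such a set, let $B(k)_\cC$ be the algebra with generators $\cC$ and with the relations $\Rel(F)$ for all flats $F$ coloured in $\cC$. By the first paragraphs of this subsection, killing the colours outside $\cC$ defines a map $B(k)\to B(k)_\cC$. So $B(k)_\cC$ is a Hopf subalgebra and a retract of $B(k)$.

Let $\cC_Y(k)$ be the set of $k$-colours whose coset meets $Q(k)_{\Delta_Y}$. It is $W_Y$-invariant and contains $c_k(\Phi_Y)$.

\begin{Lemma}\label{lem:colours}
The sets $\cC_Y(k)$ are closed. Given $j$, the following hold for large $k$.
\begin{enumerate}
\item Elements of $\Phi_Y$ with the same $k$-colour lie in the same $N_Y(j)$-orbit.
\item Every flat coloured in $\cC_Y(k)$ has an $N(j)$-translate contained in $\Phi_Y$.
\end{enumerate}
\end{Lemma}
\begin{proof}
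Fix a vertex $\sigma$, and let $y$ be the image of $\rho_{\Delta_Y}(x(\sigma))^{-1}x(\sigma)$ in $Q(k)$. By \eqref{eq:retractions} there is a least set $Z$ with $y\in Q(k)_Z$, and $a\in\Phi_\sigma$ has its colour in $\cC_Y(k)$ exactly when $Z\subseteq a^\perp$. So $\cC_Y(k)$ is closed by Lemma~\ref{lem:labels}(3).

If a flat $F\subseteq\Phi_\sigma$ is coloured in $\cC_Y(k)$, then $Z\subseteq F^\perp$, so $x(\sigma)Q(k)_{F^\perp}$ meets $Q(k)_{\Delta_Y}$. Proposition~\ref{prop:tower}(2) gives $n\in N(j)$ and a path labelled in $F^\perp$ from $n\sigma$ to $\Sigma_Y$. This path is fixed by $nF$, so $nF\subseteq\Phi_Y$. This proves (2).

For (1), let $a,a'$ have the same colour and fix the vertices $\sigma,\sigma'\in\Sigma_Y$ respectively. By \eqref{eq:retractions}, $x(\sigma)^{-1}x(\sigma')\in Q(k)_{a^\perp\cap\Delta_Y}$. So for some $n\in N(j)$ there is a path labelled in $a^\perp\cap\Delta_Y$ from $n\sigma$ to $\sigma'$. The path lies in $\Sigma_Y$, so $n\in W_Y$. It is fixed by $na$, so $na=a'$ by Lemma~\ref{lem:labels}(3).
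\end{proof}

\begin{Lemma}\label{lem:faithful}
A nonzero element $b\in B$ has nonzero image in $B(k)$ for large $k$.
\end{Lemma}
\begin{proof}
Choose a finite convex subcomplex $K\subseteq\Sigma$ such that $U=\bigcup_{\tau\in K^{(0)}}\Phi_\tau$ contains every reflection occurring in $b$. Take $k$ large enough for Proposition~\ref{prop:tower}(2) with $j=1$, and so that the cosets of two elements $a,a'\in U$ meet in $Q(k)$ only if they meet in $\A$. In that case $\Fix(a)$ meets $\Fix(a')$, by the Helly property for convex subcomplexes of a CAT(0) cube complex. In particular $c_k$ is injective on $U$, by Lemma~\ref{lem:labels}(3). Put $\cC=c_k(U)$.

Given a vertex $\sigma$, let $E=\{a\in\Phi_\sigma:c_k(a)\in\cC\}$, and let $E'\subseteq U$ be the set with the same colours. The cosets of these colours all contain $x(\sigma)$. So the fixed sets of the elements of $E'$ meet pairwise, and they also meet $K$. By the Helly property, $E'\subseteq\Phi_\tau$ for some vertex $\tau\in K$. Then $x(\sigma)^{-1}x(\tau)\in Q(k)_{E^\perp}$ by \eqref{eq:retractions}. Hence some $n\sigma$ with $n\in N$ is joined to $\tau$ by a path labelled in $E^\perp$.

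The set $F=\{a\in\Phi_\sigma:E^\perp\subseteq a^\perp\}$ is a flat containing $E$, and $nF\subseteq\Phi_\tau\subseteq U$. For $a\in F$ we have $x(\sigma)Q(k)_{a^\perp}=x(\tau)Q(k)_{a^\perp}$, so $c_k(na)=c_k(a)$. Therefore $F=E$. Thus $\cC$ is closed, and every flat coloured in $\cC$ has a translate in $U$ with the same colours.

It follows that $c_k(a)\mapsto t_a$, for $a\in U$, defines a homomorphism $B(k)_\cC\to B$. The composite $B\to B(k)\to B(k)_\cC\to B$ fixes $b$, which proves the lemma.
\end{proof}

We now form skew group algebras, with the group in degree zero. Limits and completed tensor products are taken degree by degree. Put
\[
R_Y(j)=\big(B_Y/(t_a-t_{na}:n\in N_Y(j))\big)\rtimes W_Y/N_Y(j),\qquad R_Y=\varprojlim R_Y(j),\qquad R=R_S.
\]
Each $R_Y(j)$ is finite dimensional in every degree.

\begin{Proposition}\label{prop:free}
The map $B\to R$ is injective. For every $Y$ there is a graded profinite vector space $\Omega_Y$ with $R\cong R_Y\,\widehat\otimes\,\Omega_Y$ as graded left $R_Y$-modules. In particular $R_Y\to R$ is injective.
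\end{Proposition}
\begin{proof}
Let $H_Y(k)=B(k)_{\cC_Y(k)}\rtimes W_Y/N_Y(k)$, a subalgebra of $H_S(k)=B(k)\rtimes W/N(k)$. There are natural maps $R_Y(k)\to H_Y(k)$. Given $j$, choose $i\geq j$ for which Lemma~\ref{lem:colours}(1) holds. Then choose $k\geq i$ for which Lemma~\ref{lem:colours}(2) holds with $i$ in place of $j$.

By (2), each colour in $\cC_Y(k)$ determines the $i$-colour of some $a\in\Phi_Y$. By (1), the element $t_a\in R_Y(j)$ does not depend on the choice of $a$. Applying (2) to flats shows that this assignment respects the relations. We obtain a homomorphism $H_Y(k)\to R_Y(j)$ whose composites with the natural maps are the transition maps. Hence
\begin{equation}\label{eq:limit}
R_Y=\varprojlim H_Y(k).
\end{equation}
The first claim now follows from Lemma~\ref{lem:faithful}.

Let a prime denote the subalgebra obtained by replacing $W_Y$ with $N_Y$. A connected graded Hopf algebra is free over each Hopf subalgebra \cite[Thm 4.4]{MM}, and a group algebra is free over the algebra of a subgroup. So $H'_S(k)$ is a free left $H'_Y(k)$-module. The bar complexes computing $\Tor^{H'_Y(k)}(\F,H'_S(k))$ are finite dimensional in each degree, so their homology commutes with the inverse limit. Thus the profinite $\Tor_1^{R'_Y}(\F,R')$ vanishes.

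Since $N_Y/N_Y(k)$ is a $p$-group, $R'_Y$ is local with residue field $\F$. By Nakayama's lemma, a continuous graded section of $R'\to\F\widehat\otimes_{R'_Y}R'$ exhibits $R'$ as a free $R'_Y$-module. Finally, $R$ is the direct sum of $[W:W_YN]$ copies of $R_Y\otimes_{R'_Y}R'$.
\end{proof}

\subsection{Main proof}
\begin{proof}[Proof of Theorem~\ref{thm:FC}]
Let $G$ be the preimage of $N$ in $A$, and let $G_Y=G\cap A_Y$. These groups do not depend on $p$. Let $I_Y\subseteq J_Y$ be the kernels of the maps from $\F A_Y$ to $\F W_Y$ and to $\F[W_Y/N_Y]$ respectively. The algebra $\F A_Y/J_Y^m$ is finite, and the image of $G_Y$ in it is $G_Y/D_m(G_Y)$. So
\[
\Lambda_Y=\varprojlim_m\F A_Y/J_Y^m
\]
contains the pro-$p$ completion of $G_Y$. We filter $\Lambda_Y$ by the closures of the powers of $I_Y$. This filtration is complete and separated.

\setcounter{step}{0}
\begin{step} There are natural surjections $\theta_Y\colon R_Y\to\gr\Lambda_Y$, and $\theta_Y$ is an isomorphism if $Y$ is spherical.\end{step}
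For the $I_Y$-adic filtration we have $\gr\F A_Y=\gr\F P_Y\rtimes W_Y$, which is a quotient of $B_Y\rtimes W_Y$. The image of $N_Y$ in $\gr(\F A_Y/J_Y^m)$ is a finite $p$-group. By Proposition~\ref{prop:tower}(1), the image of $N_Y(j)$ is trivial for large $j$. So this algebra is a quotient of $R_Y(j)$, and passing to the limit gives $\theta_Y$. If $Y$ is spherical, then $N_Y=1$ and $J_Y=I_Y$, and both sides equal $B_Y\rtimes W_Y$.

\begin{step} Suppose that $Y$ splits as in \eqref{eq:amalgam} and that $\theta_{Y_0},\theta_{Y_1},\theta_{Y_2}$ are isomorphisms. Then there is a filtered $\Lambda_Y$-module $M$ with $\gr M=R$, on which $R_Y$ acts through $\theta_Y$ by left multiplication.\end{step}
For $i=0,1,2$, let $M_i=\Lambda_{Y_i}\widehat\otimes\,\Omega_{Y_i}$, completed for the tensor product filtration. Proposition~\ref{prop:free} identifies $\gr M_i$ with $R$ as a module over $\gr\Lambda_{Y_i}=R_{Y_i}$.

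Surjections of profinite vector spaces split. So for $i=1,2$ we can lift $\Omega_{Y_0}\subseteq R=\gr M_i$ to a continuous filtered map $\Omega_{Y_0}\to M_i$. This extends to a $\Lambda_{Y_0}$-linear map $M_0\to M_i$. The extension induces the identity of $R$, so it is a filtered isomorphism. We have now identified $M_1$ and $M_2$ with $M=M_0$ in such a way that the two actions of $A_{Y_0}$ agree. By \eqref{eq:amalgam}, $A_Y$ acts on $M$ by continuous filtered automorphisms. On $\gr M=R$ it acts by left multiplication through $W_Y$, since its generators do.

We check that this action extends to $\Lambda_Y$. Consider discrete $\F A_Y$-modules in which every vector is killed by a power of $J_Y$. This class is closed under extensions, because the powers of $J_Y$ have finite codimension and so are finitely generated as one-sided ideals. It contains the Pontryagin dual of each graded piece of $R$, since $G_Y$ acts on $R_S(j)$ through the $p$-group $N/N(j)$. Hence it contains the dual of the quotient of $M$ by any term of its filtration. So $M$ is a profinite $\Lambda_Y$-module.

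The group $P_Y$ acts trivially on $\gr M$, so $I_Y$ raises the filtration and $\gr M$ is a $\gr\Lambda_Y$-module. The resulting action of $R_Y$ is left multiplication on the images of $R_{Y_1}$ and $R_{Y_2}$. These generate a dense subalgebra, since every reflection of $W_Y$ is conjugate to an element of $Y$. The claim follows.

\begin{step} Every $\theta_Y$ is an isomorphism.\end{step}
We induct on $|Y|$, starting from Step 1. If $Y$ is not spherical and $\theta_Y(r)=0$, then Step 2 gives $r\cdot1=0$ in $R$. So $r=0$ by Proposition~\ref{prop:free}.

\begin{step} The group $G$ is residually $p$-finite.\end{step}
The composite $B\to\gr\F P\to\gr\Lambda_S\cong R$ is injective by Proposition~\ref{prop:free}. So $B=\gr\F P$, and this algebra embeds in $\gr\Lambda_S$.

Let $1\neq g\in G$. If $g\notin P$, then $g$ survives in some $p$-group $N/N(k)$. If $g\in P$, then by Lemma~\ref{lem:pure} the element $g-1$ has a nonzero leading term in $\gr\F P$. Hence $g\neq1$ in $\Lambda_S$, and $g$ survives in some $G/D_m(G)$. This proves (1).

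\begin{step} Each $G_Y$ is closed in $G$ and inherits its own pro-$p$ topology.\end{step}
By Step 3 and Proposition~\ref{prop:free}, $\gr\Lambda_Y\to\gr\Lambda_S$ is injective. So $\Lambda_Y$ embeds in $\Lambda_S$, with the induced filtration. In particular the pro-$p$ completion of $G_Y$ embeds in that of $G$, which is the claim about topologies.

Let $g\in G$ lie in the closure of $G_Y$, and let $n\in N$ be its image. Then $x(n)\in\A_{\Delta_Y}\A(k)$ for all $k$. So $x(n)\in\A_{\Delta_Y}$, and $n\in N_Y$. After multiplying by elements of $G_Y$, we may assume that $g\in P$ and that the retraction $P\to P_Y$ kills $g$. We must show that $g=1$.

Otherwise, let $b\in B$ be the nonzero leading term of $g-1$. By (P2), killing the generators outside $\Phi_Y$ sends $b$ to $0$. On the other hand $g\in\Lambda_Y$, so $b\in R_Y$. By \eqref{eq:limit}, the image of $b$ in $B(k)$ is therefore unchanged by killing the colours outside $\cC_Y(k)$.

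If $a\notin\Phi_Y$, then $\Fix(a)$ misses $\Sigma_Y$, so by the Helly property the coset of $a$ in $\A$ misses $\A_{\Delta_Y}$. Hence $c_k(a)\notin\cC_Y(k)$ for large $k$. Only finitely many reflections occur in $b$, so $b$ vanishes in $B(k)$ for large $k$. This contradicts Lemma~\ref{lem:faithful} and proves (2).

Finally, $A_Y$ is a finite union of cosets of $G_Y$, so it is separable in $A$.
\end{proof}

\section{Cohomological $p$-completeness}
We use the following result of Aschenbrenner and Friedl \cite[Cor 5.12]{AF}. If a finite graph of finitely generated groups is $p$-efficient, and its vertex and edge groups are cohomologically $p$-complete, then so is its fundamental group. Retracts and direct products of cohomologically $p$-complete groups are again cohomologically $p$-complete \cite{LS}.

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
For (1), Steps 2--4 in the proof of Theorem~\ref{thm:retracts} give a finite cover $\cG'$ which is $p$-efficient and has the same vertex groups. Its edge groups are retracts of these, so the result above applies.

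For (2), we show by induction on $|Y|$ that $G_Y$ is cohomologically $p$-complete. If $Y$ is spherical, then $G_Y=P_Y$ is a product of pure Artin groups of types $A_n$, $B_n$ and $I_2(m)$. These are cohomologically $p$-complete by \cite{AF}; see \cite[\S1.4]{JS}. Otherwise \eqref{eq:amalgam} splits $G_Y$ as a finite graph of groups whose vertex and edge groups are $A_Y$-conjugates of $G_{Y_1}$, $G_{Y_2}$ and $G_{Y_0}$. Conjugation by $A_Y$ preserves the pro-$p$ topology of $G_Y$, so this splitting is $p$-efficient by Theorem~\ref{thm:FC}. The result above completes the induction.
\end{proof}

\end{document}
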